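\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[2D Euler when velocity and vorticity grow at infinity]
{The 2D Euler equations when both velocity and vorticity grow at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
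Suppose that on the disk of radius $R$ the initial velocity of a planar ideal fluid is $O(R^\alpha)$ in mean square, $0\le\alpha<1$, and the initial vorticity is $O(R^\beta)$. We prove that the Euler equations have a global solution if $\alpha+\beta<1$ and a short-time solution if $\alpha+\beta=1$. Both statements are sharp: there are smooth data with finite lifespan on the critical line, and smooth data with no Lagrangian solution of such growth above it. We find the threshold for general growth rates and for vorticity in $L^p_{\loc}$. We also prove uniqueness under an Osgood condition that allows the vorticity to grow like $\log\log|x|$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent Cozzi and Kelliher \cite{CK} proved that the 2D Euler equations have a unique short-time solution when the initial vorticity is bounded and the initial velocity grows more slowly than $|x|^{1/2}$, and that this solution is global for certain logarithmic rates of growth. Cobb and Koch \cite{CoK} obtained global solutions for every growth exponent below $1/2$, measuring growth in mean square on disks. Both papers assume bounded vorticity, although the first suggests that some growth of the vorticity could be accommodated. The aim of this paper is to find exactly how much.

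Let $B_R(x)$ be the open disk of radius $R$ about $x$, let $B_R=B_R(0)$, and write
\[
 \norm{f}_{q,R}:=\Big(\frac1{|B_R|}\int_{B_R}|f|^q\Big)^{1/q},\qquad \norm{f}_{\infty,R}:=\norm{f}_{L^\infty(B_R)}.
\]
The answer is governed by one interpolation inequality. If a divergence-free field $u$ has mean-square size $h(R)$ on $B_R$, and its vorticity $\omega=\curl u=\partial_1u^2-\partial_2u^1$ has size $\Theta(R)\gtrsim h(R)/R$ there, then $|u|\lesssim (R\,h(R)\Theta(R))^{1/2}$. When this speed is $o(R)$, a local energy estimate closes. Otherwise we can place vortex pairs moving at a speed comparable to $R$ at larger and larger distances $R$, and all of them reach the origin within a bounded time.

To state the results we need to fix the admissible growth rates, the function spaces, and the notion of solution.

\begin{definition}[Growth bounds]\label{D:GB}
A \emph{growth bound} is a continuous, nondecreasing, concave function $h\colon[0,\infty)\to(0,\infty)$ such that
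\[
 H(r):=\int_r^\infty\frac{h(s)}{s^2}\,ds<\infty\quad\text{for }r>0.
\]
We set $\eps(r):=h(r)/r$. A \emph{vorticity bound} is a continuous, nondecreasing function $\Theta\colon[0,\infty)\to(0,\infty)$ with $\sup_r\Theta(2r)/\Theta(r)<\infty$. Given $h$, $\Theta$, and $1<p\le\infty$, we define
\begin{equation}\label{e:kappa}
 \theta:=\frac{1}{2-2/p},\qquad \kappa:=\limsup_{r\to\infty}\ \eps(r)^{1-\theta}\,\Theta(r)^{\theta}\in[0,\infty].
\end{equation}
\end{definition}

Apart from smoothness, which we do not require, these are the growth bounds of \cite{CK}. The existence and uniqueness theorems there ask that $h^2$ be a growth bound as well, and we drop that condition. For $p=\infty$ we have $\kappa^2=\limsup h(r)\Theta(r)/r$. For $p\le2$ we always have $\kappa>0$.

\begin{definition}\label{D:S}
The space $S=S^p_{h,\Theta}$ consists of the divergence-free fields $u$ on $\R^2$ with
\[
 \norm{u}_S:=\sup_{R\ge1}\ \max\Big\{\frac{\norm{u}_{2,R}}{h(R)},\ \frac{\norm{\curl u}_{p,R}}{\Theta(R)}\Big\}<\infty.
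\]
\end{definition}

Fix a radial $\phi\in C_c^\infty(B_2)$ with $\phi\ge0$, $\int\phi=1$, and $\inf_{B_1}\phi>0$. Put $\phi_r=r^{-2}\phi(\cdot/r)$ and $m_r(u)=\int\phi_ru$.

\begin{definition}[Solutions]\label{D:Sol}
A \emph{weak solution} on $[0,T]$ with initial velocity $u^0$ is a divergence-free $u\in C([0,T];L^2_{\loc})$ such that
\begin{equation}\label{e:weak}
 \int (u(t)-u^0)\cdot\varphi=\int_0^t\!\!\int u\otimes u:\nabla\varphi
\end{equation}
for all $t\in[0,T]$ and all divergence-free $\varphi\in C_c^\infty(\R^2)$. We say that it is
\begin{enumerate}[(i)]
\item a solution \emph{in $S$} if $\sup_t\norm{u(t)}_S<\infty$;
\item \emph{normalized} if $m_1(u(t))$ does not depend on $t$;
\item \emph{Lagrangian} if there is a measurable map $X$, with each $X(t,\cdot)$ measure-preserving, such that $X(t,x)=x+\int_0^tu(s,X(s,x))\,ds$ and $\omega(t,X(t,x))=\omega^0(x)$ for each $t$ and almost every $x$.
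\end{enumerate}
A \emph{global} solution in $S$ is one that is a solution in $S$ on every $[0,T]$.
\end{definition}

Normalization only fixes the frame of reference; see Section \ref{S:Weak}. When $p>2$ and $\kappa<\infty$, every weak solution in $S$ is Lagrangian, by Lemma \ref{L:Flow}.

The first two theorems determine the lifespan of solutions up to a constant factor.

\begin{theorem}\label{T:Exist}
Let $2<p\le\infty$ and $\kappa<\infty$. There is a $c=c(p)>0$ such that, whenever $u^0\in S$ and $T\kappa\norm{u^0}_S\le c$, there exists a normalized Lagrangian solution in $S$ on $[0,T]$ with initial velocity $u^0$. If $\kappa=0$, there exists a global one.
\end{theorem}

\begin{theorem}\label{T:Non}
Let $1<p\le\infty$ and $0<\kappa\le\infty$. Let $g$ and $\Psi$ be any positive, continuous, nondecreasing functions on $[0,\infty)$ with $g(r)=o(r)$ as $r\to\infty$. Then there is a smooth $u^0$ with $\norm{u^0}_S\le1$ that has no Lagrangian solution on $[0,T]$ satisfying
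\begin{equation}\label{e:class}
 \sup_{0\le t\le T}\ \sup_{R\ge1}\Big(\frac{\norm{u(t)}_{2,R}}{g(R)}+\frac{\norm{\omega(t)}_{p,R}}{\Psi(R)}\Big)<\infty
\end{equation}
for any $T>C/\kappa$. Here $C=C(p)$, and $C/\kappa=0$ if $\kappa=\infty$. The datum can be chosen to satisfy condition \eqref{e:Osgood} below.
\end{theorem}

No symmetry or normalization is imposed on the solutions that Theorem \ref{T:Non} excludes, and $g$ and $\Psi$ may be far larger than $h$ and $\Theta$. The choice $g=h$, $\Psi=\Theta$ gives the following criterion.

\begin{cor}\label{C:Iff}
Let $1<p\le\infty$. Every $u^0\in S^p_{h,\Theta}$ has a global Lagrangian solution in $S^p_{h,\Theta}$ if and only if $\kappa=0$.
\end{cor}

For uniqueness we use one condition that limits both the growth of the vorticity and its local singularities. For $j\ge1$, define $r_j$ by $\eps(r_j)=\eps(1)e^{-2^j}$, and let
\[
 W_j:=1+\sup_{1\le R\le r_j}\norm{\omega^0}_{2^j,R}.
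\]

\begin{theorem}\label{T:Unique}
Let $2<p\le\infty$ and $\kappa<\infty$, and suppose that $u^0\in S$ satisfies
\begin{equation}\label{e:Osgood}
 \sum_{j\ge1}\frac1{W_j}=\infty.
\end{equation}
Then on any interval $[0,T]$ there is at most one normalized weak solution in $S$ with initial velocity $u^0$.
\end{theorem}

Thus, for $p>2$ and $0<\kappa<\infty$, the smooth datum of Theorem \ref{T:Non} has a unique solution, and this solution ceases to exist in finite time. For $\kappa=0$, Corollary \ref{C:Cont} adds continuous dependence at data satisfying \eqref{e:Osgood}, and uniqueness for generic data. Pointwise bounds on the data also propagate, with a loss of one factor of $\Theta$.

\begin{theorem}\label{T:Point}
Let $p=\infty$ and $h(r)\Theta(r)=o(r)$. If $|u^0(x)|\le Ch(|x|)$, then any weak solution in $S$ on $[0,T]$ with initial velocity $u^0$ satisfies
\[
 |u(t,x)|\le C'h(|x|)\,\Theta(|x|),\qquad|\omega(t,x)|\le C'\Theta(|x|)
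\]
for a constant $C'$ independent of $t$ and $x$.
\end{theorem}

With $\Theta\equiv1$, Theorems \ref{T:Exist}, \ref{T:Unique}, and \ref{T:Point} give global existence and uniqueness in the space $S_h$ of \cite{CK}, for every growth bound $h$. For power laws the results take the following form, which we derive in Appendix \ref{S:Examples}.

\begin{cor}\label{C:Power}
Let $2<p\le\infty$, $h(r)=(1+r)^\alpha$, and $\Theta(r)=(1+r)^\beta$, with $0\le\alpha<1$ and $\beta\ge0$. Set $\beta_c=(1-\alpha)(1-2/p)$.
\begin{enumerate}[(i)]
\item If $\beta<\beta_c$, every $u^0\in S$ has a global solution in $S$. The normalized solution is unique if $|\omega^0(x)|\le C\log\log(e^e+|x|)$.
\item If $\beta=\beta_c$, every $u^0\in S$ has a solution in $S$ for a short time, and some smooth $u^0\in S$ has no global one.
\item If $\beta>\beta_c$, some smooth $u^0\in S$ has no Lagrangian solution on any time interval, in any space of this family.
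\end{enumerate}
\end{cor}

The theory of non-decaying solutions goes back to Benedetto, Marchioro, and Pulvirenti \cite{BMP}, who allowed sublinear velocities with vorticity in a suitable $L^q\cap L^\infty$, and to Serfati \cite{Serfati,AKLN}, who treated bounded velocity and vorticity. Cozzi \cite{Cozzi} allowed slow growth of the velocity. The spaces of \cite{CoK} are the case $p=\infty$, $\beta=0$, $\alpha<1/2$ of Corollary \ref{C:Power}. Cobb and Koch anticipate that the exponent $1/2$ is not optimal, and faster growth is recorded as open in \cite{ILN}. Linear growth has been handled under rotational symmetry by Elgindi and Jeong \cite{EJ}, and for a short time in a class of Lipschitz fields by Chae and Wolf \cite{CW}.

For bounded velocity, Taniuchi \cite{Taniuchi} and Taniuchi, Tashiro, and Yoneda \cite{TTY} allow vorticity in uniformly local Yudovich spaces, and so in $L^q_{\mathrm{ul}}$ for every finite $q$. Crippa and Stefani \cite{CS} work in $L^1\cap L^p_{\mathrm{ul}}$. Theorem \ref{T:Exist} applies to a bounded velocity whose vorticity lies in $L^p_{\mathrm{ul}}$ for a single $p>2$. Condition \eqref{e:Osgood} holds when $\norm{\omega^0}_{L^q_{\mathrm{ul}}}\le\vartheta(q)$ for a nondecreasing $\vartheta\ge1$ with $\int^\infty dq/(q\vartheta(q))=\infty$, which is the uniqueness condition of \cite{TTY}.

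Several of our tools are borrowed. The use of local energy estimates together with the transport of vorticity is due to Zelik \cite{Zelik}, and was developed in \cite{Gallay,CoK}. The uniqueness proof is a localized form of Yudovich's \cite{Y63,Y95}. Our lemma on vortex pairs combines a localized version of the center-of-mass estimate of Iftimie, Sideris, and Gamblin \cite{ISG} with the concentration of vorticity forced by energy conservation, as in Turkington \cite{Turkington}.

\begin{remark}
The threshold is sharp for velocities measured in mean square. The data in Theorem \ref{T:Non} concentrate their energy in small regions and are not bounded pointwise by $h$. For data that are so bounded we prove only that $\kappa=0$ is sufficient. We also make no claim that \eqref{e:Osgood} is necessary.
\end{remark}

Section \ref{S:Weak} discusses frames of reference. Sections \ref{S:GB} through \ref{S:Energy} collect preliminary estimates on growth bounds, the Biot--Savart law, flow maps, and local energy. We prove Theorems \ref{T:Exist} and \ref{T:Point} in Section \ref{S:Exist}, Theorem \ref{T:Unique} in Section \ref{S:Unique}, and Theorem \ref{T:Non} in Section \ref{S:Non}.

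\section{Comments on the weak formulation}\label{S:Weak}

\noindent For a Lipschitz curve $z$ with $z(0)=0$, define
\[
 u^z(t,x):=u(t,x+z(t))-\dot z(t).
\]
If $u$ is a weak solution and $z$ is $C^1$ with $\dot z(0)=0$, then $u^z$ is a weak solution with the same initial velocity. We call this a \emph{change of frame}. Uniqueness can therefore hold only after a frame has been selected.

In \cite{CK} the frame is selected by Serfati's identity, which acts as a condition at infinity (see \cite{Kelliher}). That identity pairs $u\otimes u$ with a kernel of size $|x|^{-3}$, and this is the origin of the exponent $1/2$. We select the frame near the origin instead, in the spirit of \cite{CW}, and test the equation only against fields of mean zero. The resulting kernel has size $|x|^{-4}$; see Lemma \ref{L:Id}.

A divergence-free test field in the plane has the form $\nabla^\perp\zeta$, where $\zeta\in C_c^\infty$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Hence \eqref{e:weak} is equivalent to $\partial_t\omega+\dv(u\omega)=0$ whenever $u\in L^\infty(0,T;W^{1,2}_{\loc})$. In particular, the solutions of \cite{CK} are weak solutions in our sense. By Theorem \ref{T:Unique} and Lemma \ref{L:Frame}, they differ from ours only by a change of frame.

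\section{Properties of growth bounds}\label{S:GB}

\begin{lemma}\label{L:GB}
A growth bound $h$ is subadditive. The function $\eps$ decreases strictly from $\infty$ to $0$, and $\eps\le H$. For $a\ge1$ and $0<L\le R$,
\begin{gather*}
 h(aR)\le ah(R),\qquad\eps(R)\le a\,\eps(aR),\\
 \int_R^\infty\frac{h(s)^2}{s^3}\,ds\le\eps(R)H(R),\qquad\int_L^R\frac{h(s)^2}{s^2}\,ds\le h(R)H(L).
\end{gather*}
\end{lemma}
\begin{proof}
Concavity and $h(0)>0$ make $\eps$ strictly decreasing, which gives subadditivity and $h(aR)\le ah(R)$. Monotonicity of $h$ gives $\eps(R)\le a\eps(aR)$ and $\eps\le H$, and $H(r)\to0$ as $r\to\infty$. In the two integrals, bound one factor of $h(s)/s$, respectively of $h(s)$, by its largest value.
\end{proof}

Since $h$ and $\Theta$ are both doubling, translations act boundedly on $S$, uniformly over bounded sets of translations. We will also use the following consequence of $|x|^{-4}=4\int_{|x|}^\infty s^{-5}\,ds$:
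\begin{equation}\label{e:tail}
 \int_{|x|>R}\frac{|f(x)|}{|x|^4}\,dx\le4\pi\int_R^\infty\norm{f}_{1,s}\,\frac{ds}{s^3}.
\end{equation}

\section{Biot--Savart law and local bounds on the velocity}\label{S:BS}

\noindent Let $G=(2\pi)^{-1}\log|x|$, and let $K=\nabla^\perp G$ be the Biot--Savart kernel.

\begin{prop}\label{P:Local}
Let $u\in L^2(B_{2R})$ be divergence-free with vorticity $\omega$, and let $a=\norm{u}_{2,2R}/R$. For $1<q<\infty$,
\begin{equation}\label{e:CZ}
 \norm{\nabla u}_{q,R}\le C_q\big(a+\norm{\omega}_{q,2R}\big),
\end{equation}
with $C_q\le Cq$ when $q\ge2$. For $2<p\le\infty$,
\begin{equation}\label{e:speed}
 R^{-1}\norm{u}_{\infty,R}\le C(p)\big(a+a^{1-\theta}\norm{\omega}_{p,2R}^{\theta}\big).
\end{equation}
\end{prop}
\begin{proof}
By scaling we may take $R=1$. Let $v=K*(1_{B_2}\omega)$. The Calder\'on--Zygmund inequality bounds $\nabla v$ in $L^q$, and $\norm{v}_{L^1(B_2)}\le C\norm{\omega}_{L^1(B_2)}$. Since $u-v$ is harmonic in $B_2$, interior estimates give \eqref{e:CZ}.

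Now let $b=\norm{\omega}_{p,2}$, $y\in B_1$, and $0<s\le1$. The field $v=K*(1_{B_s(y)}\omega)$ satisfies $|v|\le Cs^{1-2/p}b$, by H\"older's inequality. The mean value property of $u-v$ on $B_s(y)$ then gives $|u(y)|\le C(a/s+s^{1-2/p}b)$. The choice $s=\min\{1,(a/b)^\theta\}$ yields \eqref{e:speed}.
\end{proof}

\begin{lemma}\label{L:Compact}
Let $1<p\le\infty$, and let $g,\Psi$ be as in Theorem \ref{T:Non}. Let $u_n$ be weak solutions on $[0,T]$ for which the supremum in \eqref{e:class} is bounded uniformly in $n$. Then a subsequence of $u_n-m_1(u_n)$ converges in $C([0,T];L^2_{\loc})$. If the $u_n$ are normalized, a subsequence of $u_n$ converges in this space to a normalized weak solution that obeys the same bound.
\end{lemma}
\begin{proof}
For some $M$, all the fields $u_n(t)-m_1(u_n(t))$ belong to the set $\mathcal C$ of divergence-free $v$ with $m_1(v)=0$, $\norm{v}_{2,R}\le Mg(R)$, and $\norm{\curl v}_{p,R}\le M\Psi(R)$ for all $R\ge1$. By \eqref{e:CZ} and Rellich's theorem, $\mathcal C$ is compact in $L^2_{\loc}$.

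A harmonic function with $\norm{v}_{2,R}=o(R)$ is constant, so the curl is injective on $\mathcal C$. By compactness, the functionals $v\mapsto\int\zeta\curl v$, $\zeta\in C_c^\infty$, induce the $L^2_{\loc}$ uniform structure on $\mathcal C$. By \eqref{e:weak}, each of them is Lipschitz in time along $u_n$, uniformly in $n$. The Arzel\`a--Ascoli theorem now applies. In the normalized case the $m_1(u_n)$ are bounded constants, and we can pass to the limit in \eqref{e:weak}.
\end{proof}

\section{Flow map bounds}\label{S:Flow}

\noindent In Sections \ref{S:Flow} through \ref{S:Unique} we assume that $2<p\le\infty$ and $\kappa<\infty$. By Proposition \ref{P:Local}, a weak solution in $S$ then belongs to $L^\infty(0,T;W^{1,2}_{\loc})$ and satisfies
\begin{equation}\label{e:linear}
 |u(t,x)|\le C(1+|x|).
\end{equation}
We use the following theorem of DiPerna and Lions \cite[Sections II and III]{DL}. A divergence-free $u\in L^\infty(0,T;W^{1,2}_{\loc})$ satisfying \eqref{e:linear} has a measure-preserving flow $X$, and every weakly continuous solution $f\in L^\infty(0,T;L^2_{\loc})$ of $\partial_tf+\dv(uf)=0$ satisfies $f(t,X(t,x))=f(0,x)$ for each $t$ and almost every $x$.

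\begin{lemma}\label{L:Flow}
Every weak solution in $S$ is Lagrangian. Let $L\ge1$, let $b(t)=\sup_{R\ge L}\norm{u(t)}_{\infty,R}/R$, and suppose that $\exp\int_0^tb\le\Lambda$. Then
\[
 \norm{\omega(t)}_{q,R}\le\Lambda\norm{\omega^0}_{q,\Lambda R}\qquad\text{for }R\ge L,\ 2\le q\le\infty.
\]
\end{lemma}
\begin{proof}
The first assertion is the theorem just quoted. Since $|u(t,x)|\le b(t)\max\{L,|x|\}$, Gronwall's inequality shows that a particle lying in $B_R$ at time $t$ started in $\overline{B}_{\Lambda R}$. Hence $\norm{\omega(t)}_{L^q(B_R)}\le\norm{\omega^0}_{L^q(B_{\Lambda R})}$.
\end{proof}

\begin{lemma}\label{L:Frame}
Let $u$ be a weak solution in $S$, and let $L\ge1$. There is exactly one change of frame for which $m_L(u^z(t))$ is constant, and $u^z$ is a solution in $S$.
\end{lemma}
\begin{proof}
The requirement is that $\dot z=(\phi_L*u(t))(z)-m_L(u^0)$ and $z(0)=0$. The right side is continuous, locally Lipschitz in $z$, and of linear growth by \eqref{e:linear}. It vanishes at $t=0$, $z=0$.
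\end{proof}

\section{Local energy estimates}\label{S:Energy}

\noindent Let $\varphi\in H^1$ be a vector field supported in $B_{2r}$ with $\int\varphi=0$, and let $P[\varphi]=G*\dv\varphi$. Then
\begin{equation}\label{e:P}
 \norm{\nabla^2P[\varphi]}_{L^2}=\norm{\dv\varphi}_{L^2},\qquad
 |\nabla^iP[\varphi](x)|\le C_i\frac{r\norm{\varphi}_{L^1}}{|x|^{2+i}}\quad\text{for }|x|\ge4r.
\end{equation}
The second bound holds because $P[\varphi](x)=\int(\nabla G(x-y)-\nabla G(x))\cdot\varphi(y)\,dy$.

\begin{lemma}\label{L:Id}
For any such $\varphi$ and any weak solution $u$ in $S$,
\begin{equation}\label{e:Id}
 \int(u(t)-u(s))\cdot\varphi=\int_s^t\!\!\int u\otimes u:\big(\nabla\varphi-\nabla^2P[\varphi]\big).
\end{equation}
\end{lemma}
\begin{proof}
By density, \eqref{e:P}, and \eqref{e:tail}, we may assume that $\varphi$ is smooth. Write $\varphi=\nabla P+\nabla^\perp\psi$, where $P=P[\varphi]$ and $\psi=G*\curl\varphi$ has the same decay as $P$. Let $\chi_\rho=\chi(\cdot/\rho)$, where $\chi\in C_c^\infty(B_2)$, $0\le\chi\le1$, and $\chi=1$ on $B_1$. We use $\nabla^\perp(\chi_\rho\psi)$ as the test field in \eqref{e:weak}.

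For large $\rho$, the field $\nabla^\perp(\chi_\rho\psi)+\nabla(\chi_\rho P)-\varphi$ is supported in $B_{2\rho}$ and is $O(\rho^{-3})$. Since $u$ is orthogonal to $\nabla(\chi_\rho P)$, the left side differs from that of \eqref{e:Id} by $O(\eps(\rho))$. The right side converges by dominated convergence, because $\int|u|^2(1+|x|)^{-4}$ is bounded, by \eqref{e:tail} and Lemma \ref{L:GB}.
\end{proof}

We apply \eqref{e:Id} to the local means $m_r(u)$ and to the local oscillations
\[
 \sigma_r(u):=\Big(\int\phi_r|u-m_r(u)|^2\Big)^{1/2}.
\]
Together these are comparable to the local energy:
\begin{equation}\label{e:equiv}
 C^{-1}\norm{u}_{2,r}\le\sigma_r(u)+|m_r(u)|\le C\norm{u}_{2,2r}.
\end{equation}

\begin{lemma}\label{L:Mean}
For a weak solution $u$ in $S$ and $1\le r\le R$,
\[
 \Big|\frac{d}{dt}\big(m_R(u)-m_r(u)\big)\Big|\le C\int_r^{4R}\norm{u}_{2,s}^2\,\frac{ds}{s^2}.
\]
\end{lemma}
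\begin{proof}
Take $\varphi=(\phi_R-\phi_r)e_i$, so that $P[\varphi]=\partial_iG*(\phi_R-\phi_r)$. This vanishes outside $B_{2R}$ by Newton's theorem. By scaling, $|\nabla\phi_s|+|\nabla^3G*\phi_s|\le C(s+|x|)^{-3}$. The derivative is therefore at most $C\int_{B_{2R}}|u|^2(r+|x|)^{-3}$. To finish, use $(r+|x|)^{-3}\le C\int_{\max\{r,|x|\}}^{4R}s^{-4}\,ds$ for $|x|\le2R$.
\end{proof}

\begin{prop}\label{P:Energy}
Let $u_1,u_2$ be weak solutions in $S$ and let $r\ge1$. Put $w=u_1-u_2$, $\tilde w=w-m_r(w)$, and $v=|u_1|+|u_2|$. Then $\sigma_r(w)^2$ is Lipschitz in time, and
\begin{align*}
 \Big|\frac d{dt}\sigma_r(w)^2\Big|
 &\le C\,\frac{\norm{v}_{\infty,4r}}r\norm{w}_{2,4r}^2
 +Cr\norm{w}_{2,4r}\int_{4r}^\infty\norm{w}_{2,s}\norm{v}_{2,s}\,\frac{ds}{s^3}\\
 &\qquad+2\int\phi_r|\tilde w|\,|w|\,|\nabla u_2|,
\end{align*}
where $C$ is an absolute constant.
\end{prop}
\begin{proof}
Let $F=u_1\otimes u_1-u_2\otimes u_2$, so that $|F|\le|w|v$. The field $\varphi(t)=\phi_r\tilde w(t)$ has mean zero, and
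\[
 \sigma_r(w(t))^2-\sigma_r(w(s))^2=\int(w(t)-w(s))\cdot(\varphi(t)+\varphi(s)).
\]
We apply \eqref{e:Id} with the test field $\varphi(t)+\varphi(s)$. Now $\varphi$ is bounded in $H^1$ and continuous in $L^2$, hence weakly continuous in $H^1$. Also, $F$ is continuous in $L^2(B_{4r})$ and, by \eqref{e:tail}, in $L^1((1+|x|)^{-4}dx)$. Using \eqref{e:P} and letting $s\to t$, we find that $\sigma_r(w)^2$ is Lipschitz, with
\[
 \frac12\frac d{dt}\sigma_r(w)^2=\int F:\nabla\varphi-\int F:\nabla^2P[\varphi].
\]
Since $\dv F=u_1\cdot\nabla\tilde w+w\cdot\nabla u_2$,
\[
 \int F:\nabla\varphi=\frac12\int|\tilde w|^2\,u_1\cdot\nabla\phi_r-\int\phi_r\,\tilde w\cdot(w\cdot\nabla u_2).
\]
These two integrals are bounded by the first and third terms in the statement.

For the remaining integral, $\dv\varphi=\nabla\phi_r\cdot\tilde w$, so that $\norm{\dv\varphi}_{L^2}\le Cr^{-2}\norm{w}_{2,4r}$. Also $\norm{\varphi}_{L^1}\le C\norm{w}_{2,4r}$ and $\norm{F}_{L^2(B_{4r})}\le Cr\norm{v}_{\infty,4r}\norm{w}_{2,4r}$. By \eqref{e:P}, the part over $B_{4r}$ is bounded by the first term. By \eqref{e:P} and \eqref{e:tail}, the part outside $B_{4r}$ is bounded by the second.
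\end{proof}

\section{Existence}\label{S:Exist}

\noindent The main estimate holds in a frame adapted to a large radius $L$. It will be important later that its constants do not depend on $h$ or $\Theta$.

\begin{prop}\label{P:Apriori}
There are $A_0,c_0>0$, depending only on $p$, with the following property. Suppose that $L\ge1$ and $k>0$ satisfy
\begin{equation}\label{e:Lk}
 H(r)\le k,\qquad\eps(r)^{1-\theta}\Theta(r)^\theta\le k\qquad\text{for all }r\ge L.
\end{equation}
Let $u$ be a weak solution in $S$ on $[0,T]$, where $T\le c_0/k$. Assume that $\norm{u^0}_S\le1$ and that $m_L(u(t))$ is constant. Then for $t\le T$ and $R\ge L$,
\[
 \norm{u(t)}_{2,R}\le A_0h(R),\qquad\norm{\omega(t)}_{p,R}\le2\Theta(2R),\qquad\norm{u(t)}_{\infty,R}\le A_0kR.
\]
\end{prop}
\begin{proof}
In this proof $C$ depends only on $p$. Let $b(t)$ be as in Lemma \ref{L:Flow}, and let
\[
 A(t)=\sup_{R\ge L}\frac{\sigma_R(u(t))+|m_R(u(t))|}{h(R)}.
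\]
Both functions are bounded. By \eqref{e:equiv}, we have $\norm{u}_{2,R}\le CAh(R)$ for $R\ge L$, and $A(0)\le C_1$ for an absolute constant $C_1\ge1$. Proposition \ref{P:Energy} with $u_2=0$, Lemma \ref{L:Mean} with $r=L$, and Lemma \ref{L:GB} give, for $R\ge L$,
\begin{equation}\label{e:ODE}
 \Big|\frac d{dt}\sigma_R(u)^2\Big|\le C(A^2b+A^3k)\,h(R)^2,\qquad\Big|\frac d{dt}m_R(u)\Big|\le CA^2k\,h(R).
\end{equation}
In particular, $A$ is continuous.

Let $[0,t_1]\subseteq[0,T]$ be the largest interval on which $A\le3C_1$ and $\int_0^tb\le\log2$. On this interval, Lemma \ref{L:Flow} gives $\norm{\omega}_{p,R}\le2\Theta(2R)$ for $R\ge L$. Then \eqref{e:speed}, Lemma \ref{L:GB}, and \eqref{e:Lk} yield
\[
 b(t)\le C\sup_{R\ge L}\big(\eps(4R)+\eps(4R)^{1-\theta}\Theta(4R)^\theta\big)\le Ck.
\]
Integrating \eqref{e:ODE}, we obtain $A(t)\le C_1+C(kt)^{1/2}+Ckt$ and $\int_0^tb\le Ckt$ on $[0,t_1]$. If $c_0$ is small, these bounds are at most $2C_1$ and $1/2$, respectively. Hence $t_1=T$, and the three estimates follow.
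\end{proof}

\begin{cor}\label{C:Bound}
If $T\kappa M<c_0$, then the normalized weak solutions in $S$ on $[0,T]$ with $\norm{u^0}_S\le M$ satisfy $\sup_t\norm{u(t)}_S\le C(T,M,p,h,\Theta)$.
\end{cor}
\begin{proof}
The scaling $u\mapsto\lambda u(\lambda t,x)$ reduces us to $M=1$. Since $k=c_0/T>\kappa$, there is an $L$ for which \eqref{e:Lk} holds. Use Lemma \ref{L:Frame} to choose $v=u^z$ with $m_L(v)$ constant, and apply Proposition \ref{P:Apriori} to $v$. We have $u(t,x)=v(t,x-z)+\dot z$ and $m_1(u)=m_1(u^0)$, so
\[
 |\dot z|\le|m_1(u^0)|+A_0k(L+2+|z|).
\]
By Gronwall's inequality, $z$ and $\dot z$ are bounded independently of $u$. The estimates on $v$ therefore transfer to $u$. The radii $1\le R\le L$ cost only a constant depending on $L$.
\end{proof}

\begin{lemma}\label{L:Approx}
Every $u^0\in S$ is the limit in $L^2_{\loc}$ of divergence-free fields $u_n^0\in C_c^\infty$ with $\norm{u_n^0}_S\le C_2\norm{u^0}_S$, where $C_2$ is an absolute constant.
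\end{lemma}
\begin{proof}
Assume that $\norm{u^0}_S=1$. Let $\psi_n$ be the stream function of $u^0$ that has mean zero on $B_{2n}$, and let $v_n=\nabla^\perp(\chi_n\psi_n)$, with $\chi_n$ as in Lemma \ref{L:Id}. Then $v_n=u^0$ on $B_n$, and Poincar\'e's inequality gives $\norm{v_n}_{L^2}\le Cnh(n)$. Hence $\norm{v_n}_{2,R}\le Ch(R)$ for all $R\ge1$.

The function $\curl v_n-\chi_n\omega^0$ vanishes on $B_n$. By \eqref{e:speed}, it is bounded by
\[
 Cn^{-1}\norm{u^0}_{\infty,2n}\le C\big(\eps(4n)+\eps(4n)^{1-\theta}\Theta(4n)^\theta\big)=o(\Theta(n)),
\]
since $\theta<1$ and $\Theta$ is doubling. So $\norm{v_n}_S$ is bounded by an absolute constant for large $n$. Finally, mollify $v_n$ at a scale $s_n\le1/n$ so small that $\Theta(R+s_n)\le2\Theta(R)$ for $R\le3n$. This increases the norm by at most an absolute factor.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Exist}}]
Let $c=c_0/(2C_2)$, and take $u_n^0$ from Lemma \ref{L:Approx}. Each $u_n^0$ has a global classical solution, whose velocity and vorticity are bounded on bounded time intervals \cite[Chapter 4]{MB}. We normalize it by Lemma \ref{L:Frame} and call the result $u_n$. By Corollary \ref{C:Bound}, the $u_n$ are uniformly bounded in $S$ on $[0,T]$. Lemma \ref{L:Compact} produces a normalized weak solution in $S$ with initial velocity $u^0$, and it is Lagrangian by Lemma \ref{L:Flow}. If $\kappa=0$, every $T$ is allowed, and a diagonal subsequence gives a global solution.
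\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Point}}]
The bound on $\omega$ follows from the definition of $S$. For the bound on $u$, we may assume by scaling that $|u^0(x)|\le h(|x|)$ and $|\omega^0(x)|\le\Theta(|x|)$. Fix $x_0$ and let $\rho=|x_0|$. All constants below are independent of $x_0$.

The functions $h_0(r)=h(\rho+r)$ and $\Theta_0(r)=\Theta(\rho+r)$ are a growth bound and a vorticity bound. The translate $u(t,x_0+\cdot)$ is a solution in $S^\infty_{h_0,\Theta_0}$, with initial norm at most $1$. Let $k=c_0/T$ and $L=Mh(\rho)\Theta(\rho)$. For $r\ge L$,
\[
 \int_r^\infty\frac{h_0(s)}{s^2}\,ds\le\frac{h(\rho)}L+H(L),\qquad
 \frac{h_0(r)\Theta_0(r)}r\le\frac{h(2\rho)\Theta(2\rho)}L+\frac{h(2r)\Theta(2r)}r.
\]
Since $L\ge Mh(0)\Theta(0)$, a large $M$, independent of $x_0$, makes \eqref{e:Lk} hold for $h_0$ and $\Theta_0$. Note that $h(\rho)\le CL$ and $L\le C(1+\rho)$.

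Choose $z$ so that $v(t,x)=u(t,x_0+x+z)-\dot z$ has $m_L(v)$ constant. Proposition \ref{P:Apriori} applies to $v$. With $R=L+\rho+|z|$ we have $B_R(x_0+z)\subseteq B_{2R}$, and so
\[
 |\dot z|\le\norm{v}_{2,R}+2\norm{u}_{2,2R}\le Ch(2R)\le C(h(\rho)+|z|).
\]
Thus $|z|+|\dot z|\le Ch(\rho)$, and $|u(t,x_0)|\le|v(t,-z)|+|\dot z|\le A_0k(L+|z|)+|\dot z|\le CL$.
\end{proof}

\section{Uniqueness}\label{S:Unique}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Unique}}]
Let $u_1,u_2$ be two such solutions, and let $w=u_1-u_2$. Constants may depend on the solutions and on $T$, but not on $j$, $q$, $R$, or $t$. Define
\[
 D(t)=\sup_{R\in\{1,2,4,\dots\}}\frac{\sigma_R(w(t))}R.
\]
Since $\sigma_R(w)/R\le C\eps(R)\to0$, the function $D$ is continuous, and $D(0)=0$. We have $m_1(w)=0$, and $\phi_R\le C\phi_{2R}$ gives $|m_{2R}(w)-m_R(w)|\le C\sigma_{2R}(w)$. Summing over dyadic radii and using \eqref{e:equiv}, we obtain
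\begin{equation}\label{e:wD}
 |m_R(w)|+\norm{w}_{2,R}\le CRD\qquad\text{for all }R\ge1.
\end{equation}
It therefore suffices to show that $D\equiv0$.

We apply Proposition \ref{P:Energy} with $r=R$. By \eqref{e:linear}, \eqref{e:wD}, and $H(1)<\infty$, its first two terms are at most $CR^2D^2$. For the third, let $f=|w|+|m_R(w)|$, so that $\norm{f}_{2,2R}\le CRD$ and $\norm{f}_{\infty,2R}\le CR$. For $q\ge2$, H\"older's inequality bounds this term by
\[
 C\norm{\nabla u_2}_{q,2R}\norm{f}_{\infty,2R}^{2/q}\norm{f}_{2,2R}^{2-2/q}\le Cq\big(1+\norm{\omega^0}_{q,\Lambda R}\big)R^2D^{2-2/q}.
\]
Here we used \eqref{e:CZ} and Lemma \ref{L:Flow}, and $\Lambda\ge1$ is a fixed constant.

Since $h$ is nondecreasing, $r_j/r_{j-1}\ge e^{2^{j-1}}$, which exceeds $\Lambda$ for large $j$. Taking $q=2^j$ gives
\begin{equation}\label{e:near}
 \frac d{dt}\frac{\sigma_R(w)^2}{R^2}\le C2^jW_j\,D^{2-2^{1-j}}\qquad\text{for }1\le R\le r_{j-1}.
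\end{equation}
Let $d_j=e^{-2^{j-3}}$. For the remaining radii and for large $j$,
\begin{equation}\label{e:far}
 \frac{\sigma_R(w)}R\le C\eps(r_{j-1})\le Cd_{j+1}^2\le d_{j+1}\qquad\text{for }R>r_{j-1}.
\end{equation}

Suppose that $D\not\equiv0$. For large $j$ there is then a first time $t_j$ at which $D=d_j$, and $t_{j+1}<t_j$. On $[t_{j+1},t_j]$, let $\bar D(t)=\max_{s\le t}D(s)$. Then $\bar D\ge d_{j+1}$, so $\bar D^{-2^{1-j}}\le e^{1/2}$. By \eqref{e:near} and \eqref{e:far},
\[
 \bar D(t)^2\le d_{j+1}^2+C2^jW_j\int_{t_{j+1}}^t\bar D(s)^2\,ds.
\]
Gronwall's inequality gives $2^{j-2}=\log(d_j^2/d_{j+1}^2)\le C2^jW_j(t_j-t_{j+1})$. Thus $1/W_j\le C(t_j-t_{j+1})$ for all large $j$, and summing over $j$ contradicts \eqref{e:Osgood}.
\end{proof}

Let $\mathcal K$ be the closure in $L^2_{\loc}$ of the set of divergence-free $u^0\in C_c^\infty$ with $\norm{u^0}_S\le1$. It is compact, and by Lemma \ref{L:Approx} it contains the ball of radius $1/C_2$ in $S$. The second part of the next corollary uses a familiar Baire category argument; see \cite{Galeati} for generic results with finite energy.

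\begin{cor}\label{C:Cont}
Let $\kappa=0$.
\begin{enumerate}[(i)]
\item Let $u_n^0$ be bounded in $S$ and converge in $L^2_{\loc}$ to a field $u^0$ satisfying \eqref{e:Osgood}. Then any normalized solutions in $S$ on $[0,T]$ with data $u_n^0$ converge in $C([0,T];L^2_{\loc})$ to the one with datum $u^0$.
\item The data that have exactly one global normalized solution in $S$ form a residual subset of $\mathcal K$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) follows from Corollary \ref{C:Bound}, Lemma \ref{L:Compact}, and Theorem \ref{T:Unique}. For (ii), let $F_m$ be the set of $u^0\in\mathcal K$ that have two normalized solutions in $S$ on $[0,m]$ at distance at least $1/m$ in $C([0,m];L^2(B_m))$. It is closed, by Corollary \ref{C:Bound} and Lemma \ref{L:Compact}. By Theorem \ref{T:Unique} it contains no field in $C_c^\infty$, so it is nowhere dense. Uniqueness holds outside $\bigcup_mF_m$.
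\end{proof}

\section{Nonexistence}\label{S:Non}

\noindent Let $\Pi=\{x_2>0\}$, let $\bar x=(x_1,-x_2)$, and fix $\delta=e^{-200}$. We first show that a concentrated vortex pair aimed at the origin arrives there, however long the journey, even in the presence of a small amount of other vorticity with the same symmetry and sign.

\begin{prop}\label{P:Pair}
There are absolute constants $C_0,L_0,c_1>0$ such that the following holds for $L\ge L_0$. Let $\Omega^0\in C_c^\infty(\R^2)$ be odd in $x_2$. Suppose that $0\le\Omega^0\le(\pi\delta^2)^{-1}$ on $\Pi$, that $\Omega^0=(\pi\delta^2)^{-1}$ on $B_\delta((-L,1))$, and that
\[
 \int_\Pi\Omega^0\le1.01,\qquad\int_\Pi x_2\,\Omega^0\le2.
\]
Let $U=K*\Omega$ be the classical solution with initial vorticity $\Omega^0$. Then for some $t\in[0,C_0L]$,
\[
 \inf_{e\in\R^2}\norm{U(t)-e}_{L^2(B_6)}\ge c_1.
\]
\end{prop}
\begin{proof}
The vorticity remains odd, and the flow preserves $\Pi$. Let $\mu_t=\Omega(t)1_\Pi\,dx$. The bounds on its density, its mass, and $\int x_2\,d\mu_t$ persist in time. The quantity
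\[
 E=\iint\log\frac{|x-\bar y|}{|x-y|}\,d\mu_t\,d\mu_t
\]
is a multiple of the kinetic energy, and so is conserved.

\Step{Concentration.} The kernel in $E$ equals $\frac12\log(1+4x_2y_2/|x-y|^2)\ge0$. Keeping only the disk $B_\delta((-L,1))$ at $t=0$ gives $E\ge\log(1/(2\delta))$. On the other hand, the kernel is at most
\[
 2x_2y_2+\log(1/\delta)\,1_{|x-y|<1}+\log^+(\delta/|x-y|).
\]
With $Q=\sup_a\mu_t(B_1(a))$, this gives $E\le8+1.01\,(Q\log(1/\delta)+1/2)$. Hence $Q>0.9$ at all times.

Call $a$ a \emph{center} at time $t$ if $\mu_t(B_1(a))>0.9$. Two centers at the same time are less than $2$ apart, and a center at time $t$ is a center at all nearby times. The bound on $\int x_2\,d\mu_t$ gives $-1<a_2<3.3$. The bound on the density shows that
\begin{equation}\label{e:core}
 \mu_t(Z)>1/2,\qquad\text{where }Z=B_1(a)\cap\{x_2>\delta^2/2\}.
\end{equation}

\Step{Motion.} We claim that at some time in $[0,C_0L]$ there is a center with $|a_1|\le2$. Suppose not. The times with a center in $\{a_1<-2\}$ and those with a center in $\{a_1>2\}$ form two disjoint, relatively open sets that cover the interval, and $0$ lies in the first. So all centers have $a_1<-2$.

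Let $\eta(s)=(1+e^{-s-1})^{-1}$ and $J(t)=\int\eta(x_1/L)\,d\mu_t$. Then $J(0)\ge1/2$ and $J\le1.01$. For $x\in\Pi$,
\[
 U^1(x)=\frac1{2\pi}\int\Big(\frac{x_2+y_2}{|x-\bar y|^2}-\frac{x_2-y_2}{|x-y|^2}\Big)\,d\mu_t(y).
\]
We insert this in $J'=L^{-1}\int\eta'(x_1/L)U^1\,d\mu_t$ and symmetrize the second term in $x$ and $y$. Since $\eta''$ is bounded,
\begin{equation}\label{e:J}
 J'(t)\ge\frac1{2\pi L}\iint\eta'(x_1/L)\,\frac{x_2+y_2}{|x-\bar y|^2}\,d\mu_t\,d\mu_t-\frac C{L^2}.
\end{equation}
The integrand is positive. So if $L_0$ is large in terms of $C_0$, then $J\ge0.4$ on $[0,C_0L]$.

A center with $a_1\le-2L-1$ would give $J\le1.01\,\eta(-2)+0.11<0.4$. Hence for every center, $B_1(a)$ lies in $\{-3L\le x_1\le0\}$, where $\eta'(x_1/L)$ has an absolute positive lower bound. For $x,y\in Z$ we have $x_2+y_2\ge\delta^2$ and $|x-\bar y|\le10$. For large $L_0$, \eqref{e:core} and \eqref{e:J} therefore give $J'\ge c/L$, where $c>0$ is absolute and does not depend on $C_0$. With $C_0=2/c$ this contradicts $J\le1.01$, which proves the claim.

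\Step{Arrival.} At the time just found, $Z\subseteq B_5$. Let $\zeta$ be $x_2$ times a fixed nonnegative radial cutoff that equals $1$ on $B_5$ and is supported in $B_6$. Then $\zeta\Omega\ge0$, and \eqref{e:core} gives $\int\zeta\Omega\ge\delta^2/2$. Since $\int\zeta\Omega=-\int\nabla^\perp\zeta\cdot(U-e)$ for every constant $e$, the result follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Non}}]
The initial vorticity will be a lacunary sum of vortex pairs. The $n$th pair will exclude all solutions for which the supremum in \eqref{e:class} is at most $n$.

\Step{Step 1: The pairs and their norms.} A \emph{profile} is a function $f\in C_c^\infty(B_{2\delta}((0,1)))$ such that $0\le f\le(\pi\delta^2)^{-1}$, $f=(\pi\delta^2)^{-1}$ on $B_\delta((0,1))$, and $\int f\le1.005$. Its \emph{skirt} is the part outside $B_\delta((0,1))$, whose mass can be made as small as we like. Write $f_o(x)=f(x)-f(\bar x)$. Let $\gamma>0$ be a small absolute constant. For $k>0$ and $R\ge1$, define
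\[
 V=kR,\qquad\ell=\frac{\gamma h(R)}k,\qquad\omega_{R,k}(x)=\frac V\ell\,f_o\Big(\frac{x+2Re_1}\ell\Big).
\]
As $R\to\infty$ with $k$ fixed,
\begin{equation}\label{e:limits}
 R/\ell\to\infty,\qquad V/\ell\to\infty,\qquad V\ell=\gamma Rh(R)\to\infty,\qquad V\ell^2\to\infty.
\end{equation}

Assume that $\ell\le R/4$, so that $\omega_{R,k}$ is supported in $\{3R/2\le|x|\le5R/2\}$. Let $d=K*\omega_{R,k}$. The vorticity has mean zero, so
\[
 \norm{d}_{L^2}\le CV\ell,\qquad|d(0)|\le CV\ell^2/R^2,\qquad\norm{\nabla d}_{\infty,R}\le CV\ell/R^2,
\]
with absolute constants. Therefore
\begin{equation}\label{e:pairvel}
 \frac{\norm{d-d(0)}_{2,r}}{h(r)}\le C\gamma\begin{cases}\eps(R)/\eps(r)&\text{if }r\le R,\\ R/r+\ell/R&\text{if }r>R.\end{cases}
\end{equation}
Also $\norm{\omega_{R,k}}_{p,r}=0$ for $r\le R$. For $r>R$, using $1/\theta=2-2/p$,
\[
 \norm{\omega_{R,k}}_{p,r}\le C\,\frac V\ell\Big(\frac\ell r\Big)^{2/p}
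 =C\gamma^{2/p-1}\Big(\frac k{\eps(R)^{1-\theta}\Theta(R)^\theta}\Big)^{1/\theta}\Big(\frac Rr\Big)^{2/p}\Theta(R).
\]
This is at most $\frac12(R/r)^{2/p}\Theta(R)$ provided that
\begin{equation}\label{e:admissible}
 k\le\gamma_1\,\eps(R)^{1-\theta}\Theta(R)^\theta,
\end{equation}
where $\gamma_1=\gamma_1(p,\gamma)>0$ is small.

Let $k_n=\gamma_1\kappa/2$ if $\kappa<\infty$, and let $k_n=n$ if $\kappa=\infty$. Put $T_n=2C_0/k_n$. For each $n$ there are arbitrarily large $R$ that satisfy \eqref{e:admissible} with $k=k_n$. We will choose such an $R_n$ and a profile, and set $\omega_n=\omega_{R_n,k_n}$ and $d_n=K*\omega_n$. We require that
\begin{equation}\label{e:lacunary}
 \eps(R_n)\le\eps(R_{n-1})/2,\qquad\ell_n\le2^{-n-2}R_n,
\end{equation}
where $R_0=1$. In particular $R_n\ge2R_{n-1}$, so the supports are disjoint. Define
\[
 u^0=\sum_{n\ge1}\big(d_n-d_n(0)\big).
\]
By \eqref{e:pairvel} and \eqref{e:lacunary}, the series converges in $L^2_{\loc}$, and $\norm{u^0}_{2,r}\le C\gamma h(r)$. We fix $\gamma$ so that $C\gamma\le1$. The vorticity $\omega^0=\sum\omega_n$ is smooth, and hence so is $u^0$. Since the supports are disjoint and $\sum_{R_n<r}(R_n/r)^2\le4/3$, we have $\norm{\omega^0}_{p,r}\le\Theta(r)$. Thus $\norm{u^0}_S\le1$.

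\Step{Step 2: Finitely many pairs.} Suppose that $\omega_1,\dots,\omega_{n-1}$ have been chosen. Let $\omega^{(n)}=\omega_1+\dots+\omega_n$, and let $U$ be the classical solution with initial velocity $K*\omega^{(n)}$. We claim that if $R_n$ is large enough then, for every choice of the $n$th profile,
\begin{equation}\label{e:claim}
 \begin{gathered}
 \text{no Lipschitz curve $z$ with $z(0)=0$ satisfies}\\
 \norm{U^z(t)}_{2,r}\le ng(r)\ \text{ for all $r\ge1$ and almost every $t\in[0,T_n]$.}
 \end{gathered}
\end{equation}

We drop the index from $R$, $V$, and $\ell$. The rescaled solution $V^{-1}U(\ell t/V,\ell x)$ starts from a unit pair at $x_1=-L$, where $L=2R/\ell$, together with the rescaled earlier pairs. The rescaling divides their amplitude by $V/\ell$, their mass by $V\ell$, and their $x_2$-moment by $V\ell^2$. By \eqref{e:limits}, Proposition \ref{P:Pair} applies when $R$ is large. So there is a time $t\le C_0L\ell/V=T_n$ at which
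\begin{equation}\label{e:arrive}
 \inf_e\norm{U(t)-e}_{L^2(B_{6\ell})}\ge c_1V\ell.
\end{equation}
For large $R$, conservation of energy also gives $\norm{U(t)}_{L^2}\le CV\ell$ for all $t$.

Define $\rho$ by $\sqrt\pi\,\rho\,ng(\rho)=c_1V\ell/2$, and note that $\rho\to\infty$ as $R\to\infty$. If there were a curve $z$ as in \eqref{e:claim}, then for almost every $t$,
\begin{equation}\label{e:small}
 \norm{U(t)-\dot z(t)}_{L^2(B_\rho(z(t)))}\le c_1V\ell/2.
\end{equation}
With the energy bound, this gives $|\dot z|\le CV\ell/\rho\le Cng(\rho)=o(\rho)$. Moreover, $\ell^2=(\ell/V)V\ell=o(\rho g(\rho))=o(\rho^2)$. So for $R$ beyond a threshold that does not depend on $z$ or on the profile, $B_{6\ell}\subseteq B_\rho(z(t))$ for all $t\le T_n$. The left side of \eqref{e:arrive} is continuous in $t$, so \eqref{e:small} contradicts \eqref{e:arrive}. This proves the claim.

\Step{Step 3: Distant perturbations.} Now fix $\omega^{(n)}$ satisfying \eqref{e:claim}. We claim that for all large integers $N$ there is no Lagrangian solution $v$ on $[0,T_n]$ with
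\begin{equation}\label{e:nbound}
 \norm{v(t)}_{2,r}\le ng(r),\qquad\norm{\curl v(t)}_{p,r}\le n\Psi(r)\qquad(r\ge1)
\end{equation}
whose initial vorticity has the form $\omega^{(n)}+F$, where
\begin{equation}\label{e:F}
 F=0\text{ on }B_N,\qquad\int_{\{|F|\le N\}}|F|\le1/N.
\end{equation}

Suppose that there are such solutions $v_N$ along a sequence $N\to\infty$. Let $\xi_N=\curl v_N$ and $M=\norm{\omega^{(n)}}_{L^\infty}$. Since $v_N$ is Lagrangian, $\xi_N(t)$ is equimeasurable with $\omega^{(n)}+F$. For large $N$, these two summands have disjoint supports. We split $\xi_N(t)$ into three parts.
\begin{itemize}
\item The part where $|\xi_N|\le M$ is bounded in $L^1\cap L^\infty$, uniformly in $N$ and $t$.
\item The part where $M<|\xi_N|\le N$ has $L^1$ norm at most $1/N$.
\item The part where $|\xi_N|>N$ has $L^1(B_r)$ norm at most $N^{1-q}\int_{B_r}|\xi_N|^q$, where $q=\min\{p,2\}$. This tends to $0$ by \eqref{e:nbound}.
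\end{itemize}

By Lemma \ref{L:Compact}, along a subsequence $v_N-m_1(v_N)$ converges in $C([0,T_n];L^2_{\loc})$, and $m_1(v_N)$ converges weak-$*$ in $L^\infty(0,T_n)$. Let $v$ be the sum of the two limits, and let $\xi=\curl v$. We can pass to the limit in \eqref{e:weak}, because the term $m_1(v_N)\otimes m_1(v_N)$ is constant in space and contributes nothing. Thus $\xi$ is weakly continuous in time and, by the splitting above, bounded in $L^1\cap L^\infty$. It satisfies
\[
 \partial_t\xi+\dv(v\xi)=0,\qquad\xi(0)=\omega^{(n)}.
\]
By weak lower semicontinuity, the first bound in \eqref{e:nbound} holds for $v$ at almost every time.

The field $v-K*\xi$ is harmonic and has sublinear growth. So it equals $-\dot z(t)$ for a Lipschitz curve $z$ with $z(0)=0$. Then $\Omega(t,x)=\xi(t,x-z(t))$ solves $\partial_t\Omega+\dv((K*\Omega)\Omega)=0$, is bounded in $L^1\cap L^\infty$, and has initial value $\omega^{(n)}$. Such a solution is unique by Yudovich's theorem (\cite{Y63}; see also \cite[Chapter 8]{MB} and \cite{CS}). Hence $K*\Omega=U$ and $v=U^z$, which contradicts \eqref{e:claim}. This proves the claim. Let $N_n\ge N_{n-1}$ be an integer for which it holds, where $N_0=1$.

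\Step{Step 4: The induction.} At stage $n$, choose $R_n$ satisfying \eqref{e:admissible}, and so large that \eqref{e:lacunary} and \eqref{e:claim} hold and that
\[
 R_n>N_{n-1},\qquad\frac{V_n}{\pi\delta^2\ell_n}>N_{n-1}.
\]
Next choose the profile so that the two skirts of $\omega_n$ have total $L^1$ norm at most $2^{-n}/N_{n-1}$. Then obtain $N_n$ from Step 3.

For every $n$, the tail $F=\sum_{m>n}\omega_m$ satisfies \eqref{e:F} with $N=N_n$, because only its skirts contribute to the integral. Suppose that $u$ is a Lagrangian solution on $[0,T]$ with initial velocity $u^0$, that \eqref{e:class} holds, and that $T>4C_0/(\gamma_1\kappa)$. For large $n$ we have $T_n\le T$, and $u$ satisfies \eqref{e:nbound}. This contradicts Step 3.

To arrange \eqref{e:Osgood} as well, take $R_n$ so large that at least $n(1+\norm{\omega^{(n-1)}}_{L^\infty})$ indices $j$ have $r_j\le R_n$. Since $\omega^0=\omega^{(n-1)}$ on $B_{R_n}$, these indices contribute at least $n$ to $\sum1/W_j$.
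\end{proof}

\appendix
\section{Examples of growth bounds}\label{S:Examples}

\begin{proof}[Proof of Corollary \ref{C:Power}]
The function $h(r)=(1+r)^\alpha$ is a growth bound for $0\le\alpha<1$, and $\Theta(r)=(1+r)^\beta$ is a vorticity bound. Since $(1-\theta)/\theta=1-2/p$,
\[
 \eps(r)^{1-\theta}\Theta(r)^\theta\sim r^{\theta(\beta-\beta_c)}\quad\text{as }r\to\infty.
\]
So $\kappa$ equals $0$, $1$, and $\infty$ in cases (i), (ii), and (iii), respectively. The existence statements follow from Theorem \ref{T:Exist}.

For the nonexistence statements, apply Theorem \ref{T:Non} with $g(r)=(e+r)/\log(e+r)$ and $\Psi(r)=e^r$. Then \eqref{e:class} holds for every solution in every space of the family. In case (ii), weak solutions in $S$ are Lagrangian by Lemma \ref{L:Flow}, so all of them are excluded beyond a finite time.

Finally, $\log r_j\le C2^j$. If $|\omega^0(x)|\le C\log\log(e^e+|x|)$, then $W_j\le Cj$, so \eqref{e:Osgood} holds and Theorem \ref{T:Unique} gives uniqueness.
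\end{proof}

\end{document}
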